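\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[english]{babel}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\G}{\mathcal G}
\newcommand{\scal}[1]{\langle #1 \rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title{Low frequency estimates and local energy decay\\ without a model at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We estimate all powers of the resolvent of the Laplacian, sharply down to zero energy, on manifolds with uniformly convex ends. The metric need not converge at infinity and the volume growth is not prescribed. We deduce that, for each localized datum, the low frequency Schr\"odinger, Klein-Gordon and half wave flows decay at a given rate if and only if the heat flow decays at the corresponding rate. The same holds near zero energy for long range perturbations of periodic media with measurable coefficients. Strict convexity alone is not enough: in every dimension $d\geq3$ we exhibit a complete noncompact manifold of positive sectional curvature with an $L^2$ eigenfunction.
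\end{abstract}

\section{Introduction and results}

Let $(M,g)$ be a connected, complete, noncompact Riemannian manifold of dimension $d\geq2$, with compact and possibly empty boundary. Let $P=-\Delta_g$, with the Dirichlet or the Neumann condition. We say that $M$ has \emph{uniformly convex ends} if there is a smooth proper function $r:M\to[1,\infty)$, constant near $\partial M$, such that
\begin{equation}\label{H1}
|\nabla^k r|\leq C_k\, r^{1-k},\qquad k\geq1,
\end{equation}
and such that, on some set $\{r\geq R_0\}$ and for some constants $c>0$ and $0\leq b<a\leq\frac12$,
\begin{equation}\label{H2}
|dr|\geq c,\qquad r\nabla^2r\ \geq\ a\,\big(|dr|^2g-dr\otimes dr\big)-b\,dr\otimes dr .
\end{equation}
When $r$ is a distance function, (\ref{H2}) says that the principal curvatures of its level sets are at least $a/r$. We make no separate assumption on curvature, injectivity radius or volume growth. Here are some examples, in which $N$ is a closed manifold.
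\begin{enumerate}
\item Metrics $G$ on $\R^d$ with $\partial^\alpha G=O(\scal{x}^{-|\alpha|})$, provided $|G-I|+|x||\nabla G|$ is smaller than a dimensional constant near infinity. This contains all long range metrics, but $G$ need not have a limit.
\item Ends $dr^2+r^2h(\log r)$, where $h(s)$ is a path of uniformly equivalent metrics on $N$, bounded with all its derivatives, such that $h'\geq-2(1-a)h$.
\item Ends $dr^2+f(r)^2g_N$ with $f^{(k)}=O(r^{-k}f)$ and $rf'\geq af$. One can take $f=r^\alpha$ for any $\alpha>0$.
\item Manifolds of dimension $d\geq3$ with nonnegative Ricci curvature, Euclidean volume growth and $\nabla^k{\rm Rm}=O({\rm dist}^{-2-k})$. Here $r$ is a power of the Green function near infinity, by \cite{CM} and elliptic regularity; compare \cite{Do}.
\end{enumerate}
Ends of different kinds may be glued together, and the class is stable under long range perturbations of the metric.

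Our aim is to find out what determines the local decay of dispersive flows on such manifolds. For long range metrics on $\R^d$, Bouclet \cite{Bo} estimated the first powers of the resolvent near zero, and deduced local energy decay for data without spectral localization. Bony and H\"afner \cite{BH} reached the flat rates up to a factor $t^\epsilon$. Bouclet and Burq \cite{BB} removed this factor, and Royer \cite{Ro} found the leading term for the Schr\"odinger flow. For asymptotically conical manifolds we refer to \cite{Wa,SSS,GHS,BR,Gr}. In all these decay results the metric converges to a cone at a polynomial rate, and the exponents are read off from the cone. More general ends have been treated at high frequency \cite{CV} and at fixed positive energy \cite{Ku,IS2}. Those estimates do not reach zero energy, which is where the rate of decay is decided.

We begin with the resolvent. For $\lambda>0$ we set
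$$\ell=\max(1,\lambda^{-1}).$$
Unless stated otherwise, norms are those of $L^2$ or of bounded operators on $L^2$. We call $M$ non trapping if $\partial M=\emptyset$ and no half geodesic is bounded.

\begin{theo}\label{thres}
Assume (\ref{H1}) and (\ref{H2}). There is $C_0\geq0$ such that, for every integer $k\geq1$ and every $s>k-\frac12$,
\begin{equation}\label{res}
\big\|\scal{r/\ell}^{-s}(P-z)^{-k}\scal{r/\ell}^{-s}\big\|\leq C_{k,s}\Big(\frac{\ell}{\lambda}\,e^{C_0\lambda}\Big)^k,\qquad z\in\C\setminus[0,\infty),\quad\lambda=|z|^{1/2}.
\end{equation}
If $M$ is non trapping, one can take $C_0=0$.
\end{theo}

For $\lambda\leq1$ this is the bound that scaling gives in the flat case.

We turn to time decay. A \emph{rate of order $D$} is a nonincreasing function $\gamma:[0,\infty)\to(0,1]$ such that
\begin{equation}\label{rate}
\gamma(Kt)\geq cK^{-D}\gamma(t),\qquad K\geq1,\ t\geq0 .
\end{equation}
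The next theorem is the main result of the paper.

\begin{theo}\label{thmain}
Assume (\ref{H1}) and (\ref{H2}). Let $\gamma$ be a rate of order $D$, let $\nu>2D+3$ and $m>0$, and let $0\leq\psi\in C_0^\infty(\R)$ be equal to $1$ near $0$. For $u$ such that $\|r^\nu u\|\leq1$, the following estimates, each required for all $t\geq0$, are equivalent:
\begin{align}
(e^{-tP}u,u)&\leq C\gamma(t),\label{heat}\\
\big|(e^{-itP}\psi(P)u,u)\big|&\leq C\gamma(t),\label{schr}\\
\big|(e^{-it\sqrt{P+m^2}}\psi(P)u,u)\big|&\leq C\gamma(t),\label{kg}\\
\big|(e^{-it\sqrt P}\psi(P)u,u)\big|&\leq C\gamma(t^2).\label{wave}
\end{align}
Each constant is bounded in terms of any other one, independently of $u$. These estimates also imply that
$\big|(P^{-1/2}\sin(t\sqrt P)\psi(P)u,u)\big|\leq Ct\gamma(t^2)$.
\end{theo}

By polarization, the same equivalence holds for operator norms between weights $r^{-\nu}$ or compact cutoffs. Known heat kernel bounds therefore become local energy decay estimates. For $0\leq u\in C_0^\infty$, $u\neq0$, the exact size of $(e^{-tP}u,u)$ as $t\to\infty$ is known in the following cases, among others.
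\begin{center}
\begin{tabular}{l|l|l}
geometry & rate & \\ \hline
bi-Lipschitz to $\R^d$ & $t^{-d/2}$ & \cite{SC}\\
bi-Lipschitz to a manifold with ${\rm Ric}\geq0$ & $1/{\rm vol}\,B(x_0,\sqrt t)$ & \cite{SC}\\
ends $f=r^{\alpha_i}$, $\alpha_i\leq1$, with $n_i=1+(d-1)\alpha_i>2$ & $t^{-\min n_i/2}$ & \cite{GS2}\\
bi-Lipschitz to a planar exterior domain, Dirichlet & $1/(t\log^2t)$ & \cite{GS1}
\end{tabular}
\end{center}
If the ends are uniformly convex, each of these is the optimal rate in (\ref{schr}) and (\ref{kg}). The first line contains the rates of \cite{BB}. The second gives $t^{-(d+1)/4}$ on a paraboloid. Since Theorem \ref{thmain} concerns a single datum, it also detects the faster decay of data with vanishing moments.

Leading terms can be transferred too.

\begin{theo}\label{thasym}
Assume (\ref{H1}) and (\ref{H2}). Let $u\neq0$ be a compactly supported $L^2$ function and set $H(t)=(e^{-tP}u,u)$. Suppose that $H(Kt)/H(t)\to K^{-D}$ as $t\to\infty$, for some $D>0$ and all $K>0$. Then, with $\psi$ as above and $t\to+\infty$,
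$$(e^{-itP}\psi(P)u,u)\sim e^{-i\pi D/2}H(t),\qquad
(e^{-it\sqrt P}\psi(P)u,u)\sim\frac{2\Gamma(2D)}{\Gamma(D)}\,e^{-i\pi D}H(t^2).$$
\end{theo}

The real part of the last constant vanishes when $2D$ is an odd integer. In that case $\cos(t\sqrt P)$ decays faster than the half wave group, and we do not determine by how much.

The cutoff $\psi$ can be removed as follows. This extends the logarithmic and non trapping decay theorems of \cite{Bo} to uniformly convex ends.

\begin{theo}\label{thall}
Assume (\ref{H1}) and (\ref{H2}). Let $U(t)$ be $e^{-itP}$, or $e^{-it\sqrt{P+m^2}}$ with $m\geq0$.
\begin{enumerate}
\item For all $\nu,s>0$, one has $\|r^{-\nu}U(t)(1+P)^{-s/2}r^{-\nu}\|\leq C\log^{-s}(2+|t|)$.
\item In the situation of Theorem \ref{thmain}, suppose that $M$ is non trapping and that (\ref{heat}) holds. Then (\ref{schr}) holds with $\psi=1$. Moreover (\ref{kg}) and (\ref{wave}) hold with $(1+P)^{-\epsilon}$ in place of $\psi(P)$, for every $\epsilon>0$.
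\end{enumerate}
\end{theo}

Near zero energy we can also treat media which oscillate at unit scale all the way to infinity, and which may trap rays in every cell. On $L^2(\R^d,\mu\,dx)$, $d\geq2$, consider the operator
\begin{equation}\label{Pper}
P=-\mu^{-1}\dv({\bf a}\nabla),\qquad K_0^{-1}\leq{\bf a},\mu\leq K_0,
\end{equation}
defined by its quadratic form. The function $\mu$ and the real symmetric matrix ${\bf a}$ are only assumed to be measurable. Let $\delta_jf(x)=f(x+e_j)-f(x)$ and $\delta^\alpha=\delta_1^{\alpha_1}\cdots\delta_d^{\alpha_d}$.

\begin{theo}\label{thper}
There is $\epsilon=\epsilon(d,K_0)>0$ with the following property. Assume that
\begin{equation}\label{Hper}
|\delta^\alpha{\bf a}|+|\delta^\alpha\mu|\leq C_\alpha\scal{x}^{-|\alpha|}\ \text{ for all }\alpha,\qquad
\limsup_{x\to\infty}\ |x|\sum_j\big(|\delta_j{\bf a}|+|\delta_j\mu|\big)\leq\epsilon .
\end{equation}
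Then there is $\lambda_0>0$ such that (\ref{res}) holds for $\lambda\leq\lambda_0$, with $r=\scal{x}$. The conclusions of Theorems \ref{thmain} and \ref{thasym} hold when ${\rm supp}\,\psi\subset(-\infty,\lambda_0^2)$. In particular (\ref{schr})--(\ref{wave}) hold with $\gamma(t)=\scal{t}^{-d/2}$.
\end{theo}

This covers every long range perturbation of a periodic metric, altered arbitrarily on a compact set. The exactly periodic case is accessible to Bloch theory \cite{MT}, and perturbations were studied away from thresholds in \cite{GN}.

Finally we discuss the role of (\ref{H2}). We do not claim that it is necessary, but it cannot be weakened to $a=b=0$. Indeed, suppose in Example 3 that $f$ is constant on intervals $[R_j,2R_j]$ with $R_j\to\infty$. Separation of variables gives quasimodes with error $O(R_j^{-2})$, and they violate (\ref{res}) for $k=1$ and $s<1$. Even under strict convexity there may be no local decay at all.

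\begin{theo}\label{theig}
Let $d\geq3$. For $\epsilon>0$ small enough, the Laplacian of the hypersurface
$$\Sigma_\epsilon=\big\{(y,x,z)\in\R^{d-1}\times\R\times\R\ :\ |y|^2+\epsilon^{-2}x^2+e^{(y_1-z)/\epsilon}=1\big\}$$
has an $L^2$ eigenfunction. This manifold is complete, diffeomorphic to $\R^d$ and of positive sectional curvature. The proper function $r=z+2$ satisfies (\ref{H1}), $\nabla^2r>0$ everywhere, and $|dr|\to1$ at infinity.
\end{theo}

This gives a negative answer to the question, which goes back to Yau \cite{Ya}, of whether positive curvature excludes eigenvalues on complete noncompact manifolds. Affirmative answers under extra hypotheses are in \cite{EF,DG,Do}. We know of no earlier counterexample, and our construction says nothing about $d=2$.

\medskip
\noindent{\bf Remark.} We indicate which ideas are borrowed. Applying Mourre theory to $P/\lambda^2$ comes from \cite{Bo,BR}, and its combination with heat flow smoothing comes from \cite{BB}. Those papers get a strict commutator estimate from the closeness of $P/\lambda^2$ to a model operator. We have no model, and prove the estimate directly. For this we use a weighted virial identity of Froese--Herbst type \cite{FH}, with a phase that is constant near infinity as in \cite{Bu,CV}. Conditions close to (\ref{H2}) were used in \cite{IS1} to exclude eigenvalues. The conjugate operator for Theorem \ref{thper} is the usual one for the discrete Laplacian \cite{BS}. Theorem \ref{theig} adapts variational arguments for trapped modes in waveguides \cite{GJ,ELV}.

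\section{A positive commutator estimate}\label{seccomm}

In this section we assume (\ref{H1}) and (\ref{H2}), and all constants are independent of $\lambda>0$. Here and below, $\zeta$ is a smooth nonincreasing function equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. We write
$$\E(u;\Omega)=\int_\Omega|\nabla u|^2+\lambda^2|u|^2,\qquad\E(u)=\E(u;M).$$
We denote by $\mathcal C$ the space of compactly supported elements of ${\rm Dom}(P)$. Using the cutoffs $\zeta(r/R)$, one sees that it is a core for $P$.

\subsection{The inner region}

\begin{lemm}\label{hardy}
For all compactly supported $u\in H^1(M)$, one has $\int r^{-1}|u|^2\leq C_H\int r|\nabla u|^2$.
\end{lemm}

\begin{proof}
The trace of (\ref{H2}) gives $r\Delta r\geq((d-1)a-b)|dr|^2\geq c'>0$ on $\{r\geq R_0\}$. By the divergence theorem,
$$\int_{r\geq R_0}(\Delta r)|u|^2+\int_{r=R_0}|dr|\,|u|^2=-2\re\int_{r\geq R_0}\bar u\,\nabla r\cdot\nabla u .$$
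The Cauchy--Schwarz inequality then bounds the integral of $r^{-1}|u|^2$ over $\{r\geq R_0\}$. For the rest of $M$, apply the Poincar\'e inequality on a smooth compact connected domain containing $\{r\leq2R_0\}$.
\end{proof}

Fix $\epsilon_0>0$ such that $32C_H\epsilon_0^2\leq1$, and let
$$r_0=\max(R_0,\epsilon_0/\lambda).$$
Then $r_0$ is comparable to $\ell$, and $\lambda r_0\geq c(1+\lambda)$.

\begin{lemm}\label{inner}
For $u\in\mathcal C$,
\begin{equation}\label{innerest}
\E(u;r\leq2r_0)\leq F\,\Big(\E(u;3r_0\leq r\leq4r_0)+\ell^2\|(P-\lambda^2)u\|^2\Big),
\end{equation}
where $F=F(\lambda)=Ce^{C\lambda}\geq1$. If $M$ is non trapping, $F$ can be taken constant.
\end{lemm}

\begin{proof}
Let $\chi=\zeta(r/r_0-2)$ and $v=\chi u$. Suppose first that $r_0=\epsilon_0/\lambda$. Lemma \ref{hardy} gives $\|v\|^2\leq16C_Hr_0^2\|\nabla v\|^2$, hence $\lambda^2\|v\|^2\leq\frac12\|\nabla v\|^2$. Since $|\nabla\chi|\leq C\lambda$, the claim follows from the identity
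$$\|\nabla v\|^2-\lambda^2\|v\|^2=\re\big((P-\lambda^2)u,\chi v\big)+\|u\nabla\chi\|^2 .$$

Suppose next that $r_0=R_0$. Then $\lambda$ is bounded from below and $v$ is supported in a fixed compact set. The standard Carleman estimates up to the boundary \cite{LR,Bu} give
$$\E(v)\leq Ce^{C\lambda}\|(P-\lambda^2)v\|^2 .$$
If $M$ is non trapping, this holds without the exponential factor. Otherwise a sequence of counterexamples with $\lambda\to\infty$ would have a nonzero semiclassical measure on $S^*M$, compactly supported and invariant under the geodesic flow. It remains to observe that $\|[P,\chi]u\|^2\leq C\E(u;3r_0\leq r\leq4r_0)$.
\end{proof}

\subsection{The weighted virial identity}

Let $f=r^2/2$, $X=\nabla f$ and $\eta=1-\zeta(r/r_0)$. We consider the formally skew-adjoint operators
\begin{equation}\label{defD}
\D_0=X+\tfrac12\dv X,\qquad\D=\eta\D_0\eta=\eta^2X+\tfrac12\dv(\eta^2X).
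\end{equation}

\begin{prop}\label{comm}
There are $c,C,N>0$ such that, for all $\lambda>0$ and $u\in\mathcal C$,
\begin{equation}\label{commest}
\re(Pu,\D u)\ \geq\ c\,\E(u)-CF^{2N}\ell^2\|(P-\lambda^2)u\|^2 .
\end{equation}
\end{prop}

\begin{proof}
Set $\omega=|dr|^2$ and $\kappa=(a-b)/3\in(0,\frac16]$.

\smallskip
\noindent{\it Step 1: the weight.} Let $\epsilon\in(0,\frac14)$, to be fixed in Step 2. Let $\tau=C_1(1+\log F)$, where $C_1\geq1/\epsilon$ will be fixed in Step 3. Since $\tau\leq CC_1\lambda r_0$, there is $L\geq4$, independent of $\lambda$, such that $\tau L^{-\kappa}\leq\epsilon\lambda r_0$. Put $R=2Lr_0e^{2L\tau/\epsilon}$, and define for $r\geq r_0$
$$\beta(r)=\frac{\tau}{r_0}\Big(\frac r{r_0}\Big)^{-\kappa}\zeta\Big(\frac r{Lr_0}\Big),\qquad
\phi(r)=\int_r^\infty\Big(\frac\epsilon s\,\zeta\Big(\frac sR\Big)-\beta(s)\Big)ds .$$
We have $\int\beta\leq2L\tau=\epsilon\log(R/2Lr_0)$. Therefore
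\begin{equation}\label{phi1}
0\leq\phi\leq\epsilon\log(2R/r_0),\qquad\phi=0\ \text{ for } r\geq2R,\qquad\phi'\geq\frac\tau{2r_0}\ \text{ on }[r_0,4r_0].
\end{equation}
With $q=\lambda+\beta$ we also have
\begin{equation}\label{phi2}
r^{-1}\leq\epsilon q,\qquad|\phi'-\beta|+|r\phi''+\kappa\beta|\leq C\epsilon q,\qquad|r^2\phi'''|\leq Cq,
\end{equation}
where $C$ does not depend on $\epsilon,C_1,L$. Indeed, for $r\leq Lr_0$ one has $r\beta\geq\tau$ and $r\beta'=-\kappa\beta$. For $r\geq Lr_0$ one has $r^{-1}\leq\epsilon\lambda$ and $(r\partial_r)^j\beta=O(\epsilon\lambda)$.

\smallskip
\noindent{\it Step 2: the exterior estimate.} Let $v=e^\phi\eta u$ and $\theta=\phi'/r$, so that $\nabla\phi=\theta X$. Then
$$h:=e^\phi(P-\lambda^2)\eta u=\big(P-\lambda^2-\omega\phi'^2+2\theta\D_0+X\theta\big)v .$$
For real $V$ one has $\re(Vv,\D_0v)=-\frac12\int(XV)|v|^2$. Integrating by parts, we find
\begin{align}
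\re(h,\D_0v)&=\int\nabla^2f(\nabla v,\nabla\bar v)+\tfrac12X(\omega\phi'^2)|v|^2+2\theta|\D_0v|^2\nonumber\\
&\qquad+\tfrac12\int\re(\bar v\,\nabla\Delta f\cdot\nabla v)-(X^2\theta)|v|^2,\label{vir1}\\
\re(h,\omega v)&=\int\omega|\nabla v|^2-\omega(\lambda^2+\omega\phi'^2)|v|^2\nonumber\\
&\qquad+\int\re(\bar v\,\nabla\omega\cdot\nabla v)-(\nabla\phi\cdot\nabla\omega)|v|^2 .\label{vir2}
\end{align}
Let $I=\int|\nabla v|^2+q^2|v|^2$. By (\ref{H1}) and (\ref{phi2}), $\nabla\Delta f$ and $\nabla\omega$ are $O(1/r)$, and $X^2\theta=O(q/r)$. So the second lines of (\ref{vir1}) and (\ref{vir2}) are $O(\epsilon)I$. Since $\theta\geq-\epsilon r^{-2}$, we also have $\int\theta|\D_0v|^2\geq-C\epsilon I$. For the main terms, (\ref{H2}) and $a+b\leq1$ give
\begin{align*}
\nabla^2f&=r\nabla^2r+dr\otimes dr\ \geq\ a\omega g,\\
\tfrac12X(\omega\phi'^2)&=\phi'^2\,r\nabla^2r(\nabla r,\nabla r)+\omega^2r\phi'\phi''\ \geq\ -(b+\kappa)\omega^2\beta^2-C\epsilon q^2 .
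\end{align*}
We subtract $(a-\kappa)$ times (\ref{vir2}) from (\ref{vir1}). As $(a-\kappa)-(b+\kappa)=\kappa$, the result is at least
$$\int\kappa\omega|\nabla v|^2+\big((a-\kappa)\omega\lambda^2+\kappa\omega^2\beta^2\big)|v|^2\ -\ C\epsilon I .$$
The function $\omega$ is bounded from below on the support of $v$, so we can fix $\epsilon$ to make this at least $cI$. Set $Z=e^\phi(\D_0-(a-\kappa)\omega)e^\phi$. Since $|\phi'|\leq Cq$, we have proved that
\begin{equation}\label{carl}
\re\big((P-\lambda^2)\eta u,Z\eta u\big)\ \geq\ c\int_{r\geq2r_0}e^{2\phi}\big(|\nabla u|^2+\lambda^2|u|^2\big).
\end{equation}

\smallskip
\noindent{\it Step 3: gluing.} The function $[P,\eta]u$ is supported in $\{r_0\leq r\leq2r_0\}$. On this set,
$$|[P,\eta]u|\leq Cr_0^{-1}\big(|\nabla u|+\lambda|u|\big),\qquad|Z\eta u|\leq C\tau r_0e^{2\phi(2r_0)}\big(|\nabla u|+\lambda|u|\big).$$
Hence (\ref{carl}) yields
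\begin{multline*}
c\int_{r\geq2r_0}e^{2\phi}\big(|\nabla u|^2+\lambda^2|u|^2\big)+e^{2\phi(2r_0)}\E(u;r\leq2r_0)\\
\leq\re\big((P-\lambda^2)u,\eta Z\eta u\big)+C\tau e^{2\phi(2r_0)}\E(u;r\leq2r_0),
\end{multline*}
with $c$ and $C$ independent of $C_1$ and $L$. We apply (\ref{innerest}) to the last term. By (\ref{phi1}), $e^{2\phi(2r_0)}\leq e^{-\tau}e^{2\phi}$ on $[3r_0,4r_0]$. We fix $C_1$ so large that $C\tau Fe^{-\tau}\leq c/2$ for every $F\geq1$. The contribution of the annulus is then absorbed in the left hand side.

The quantities $\tau$, $R/r_0$ and $\sup e^\phi$ are now bounded by a constant times a fixed power of $F$. Since $\phi\geq0$, we get, for $N$ large enough,
$$c\,\E(u)\leq\re\big((P-\lambda^2)u,\eta Z\eta u\big)+CF^{2N}\ell^2\|(P-\lambda^2)u\|^2 .$$
Finally,
$$\eta Z\eta-\D=\eta\Big((e^{2\phi}-1)\D_0+e^{2\phi}\big(X\phi-(a-\kappa)\omega\big)\Big)\eta,$$
and $e^{2\phi}-1$ vanishes for $r\geq2R$. Increasing $N$ if needed, we thus have $\|(\eta Z\eta-\D)u\|\leq CF^N\ell\,\E(u)^{1/2}$. As $\re(u,\D u)=0$, the Cauchy--Schwarz inequality gives (\ref{commest}).
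\end{proof}

\section{Resolvent estimates}

\subsection{Weighted functional calculus}

We write $\ad_AB=[B,A]$, and use the following case of the theorem of Jensen, Mourre and Perry \cite{JMP}.

\begin{theo}[\cite{JMP}]\label{jmp}
Let $H$ and $A$ be self-adjoint. Assume that $e^{isA}$ preserves ${\rm Dom}(H)$, and that $e^{-isA}He^{isA}-H$ extends to a bounded operator which is norm smooth in $s$. Assume also that $\Pi\,i[H,A]\,\Pi\geq c\Pi$ for some $c>0$, where $\Pi={\bf 1}_{[-1,1]}(H)$. Then, for $k\geq1$ and $s>k-\frac12$,
$$\sup_{\tau\in\R\setminus0}\big\|\scal A^{-s}(H-i\tau)^{-k}\scal A^{-s}\big\|<\infty .$$
\end{theo}

The bound is automatically uniform over any family of pairs $(H,A)$ with a common $c$ and common bounds on $\|\ad_A^jH\|$, $j\geq1$. To see this, apply the theorem to the direct sum of an arbitrary sequence of such pairs.

\begin{prop}\label{abs}
Let $P\geq0$ and $A$ be self-adjoint on an $L^2$ space. Let $w\geq1$ be a function, let $\lambda>0$ and $0<\delta\leq\frac12$, and set $B=\lambda^2(P+\lambda^2)^{-1}$. Assume the following.
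\begin{enumerate}
\item The map $s\mapsto e^{-isA}Be^{isA}$ is norm smooth, and $\|\ad_A^jB\|\leq C_j$ for all $j$.
\item One has $-\Pi\,i[B,A]\,\Pi\geq c\Pi$, where $\Pi={\bf 1}_{[-\delta,\delta]}(1-2B)$.
\item For all $j\geq0$ and $s\geq0$, one has $\|w^sBw^{-s}\|+\|w^s\,\delta A\,(\ad_A^jB)\,w^{-s-1}\|\leq C_{j,s}$.
\end{enumerate}
Then, for $k\geq1$ and $s>k-\frac12$,
$$\|w^{-s}(P-z)^{-k}w^{-s}\|\leq C(\delta\lambda^2)^{-k},\qquad|z|=\lambda^2,\ z\neq\lambda^2,$$
where $C$ depends only on $k$, $s$ and the constants above.
\end{prop}

\begin{proof}
The pair $H=(1-2B)/\delta$, $\delta A$ satisfies the assumptions of Theorem \ref{jmp} uniformly, because $\ad_{\delta A}^jH=-2\delta^{j-1}\ad_A^jB$ for $j\geq1$.

We first compare $\delta A$ with $w$. For $n\geq1$, Leibniz's rule writes $A^nB$ as a linear combination of the operators $A(\ad_A^jB)A^{n-1-j}$, $0\leq j<n$. By item 3 and induction on $N$, it follows that $w^s(\delta A)^nB^Nw^{-s-n}$ is uniformly bounded for $n\leq N$ and $s\geq0$. By interpolation,
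\begin{equation}\label{Aw}
\|\scal{\delta A}^sB^Nw^{-s}\|\leq C,\qquad0\leq s\leq N .
\end{equation}
Moreover, if $\vartheta_1\in C_0^\infty(\R)$, then $\scal{\delta A}^s\vartheta_1(B)\scal{\delta A}^{-s}$ is uniformly bounded. This follows by Fourier inversion from the bounds $\|\ad_A^je^{itB}\|\leq C\scal t^j$.

We may assume that $\re z\geq0$, since otherwise the Spectral Theorem suffices. Let $\vartheta\in C_0^\infty(0,1)$ be equal to $1$ near $\frac12$. The Spectral Theorem gives $\|(P-z)^{-k}(1-\vartheta(B))\|\leq C\lambda^{-2k}$. As $|z|=\lambda^2$, the number $(z-\lambda^2)/(z+\lambda^2)$ is purely imaginary; call it $i\delta\tau$. A direct computation shows that
$$\delta(H-i\tau)=\frac{2B(P-z)}{z+\lambda^2}.$$
Hence, with $N\geq s$ and $\vartheta_1(x)=x^{k-2N}\vartheta(x)$,
$$(P-z)^{-k}\vartheta(B)=\Big(\frac2{\delta(z+\lambda^2)}\Big)^kB^N(H-i\tau)^{-k}\vartheta_1(B)B^N .$$
We conclude by Theorem \ref{jmp}, (\ref{Aw}) and the adjoint of (\ref{Aw}).
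\end{proof}

\subsection{Convex ends}

\begin{proof}[Proof of Theorem \ref{thres}]
Let $\G$ be the form domain of $P$ with the norm $\lambda^{-1}\E(u)^{1/2}$. Then $B$ is an isometry from $\G^*$ onto $\G$. Let $S^n$ be the class of tensors $T$ such that $|\nabla^kT|\leq C_kr^{n-k}$ for all $k$, uniformly in $\lambda$.

By (\ref{H1}), the vector field $Y=\eta^2X$ belongs to $S^1$. It is therefore complete, and it vanishes near $\partial M$. Its flow, acting on half densities, defines a unitary group $e^{s\D}=e^{isA}$ which is locally bounded on $\G$. We check the hypotheses of Proposition \ref{abs} with
$$w=\scal{r/\ell},\qquad\delta=c_1F^{-N}(\ell\lambda)^{-1},$$
where $N$ comes from Proposition \ref{comm} and $c_1$ is small. Note that $\ell\lambda\geq1$.

\smallskip
\noindent{\it Item 1.} For a symmetric contravariant tensor $T$ and a function $V$,
$$\big[-\dv(T\nabla)+V,\ \D\big]=\dv\big((\mathcal L_YT)\nabla\big)-YV-\tfrac12\dv(T\nabla\dv Y).$$
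By induction, $P_j:=\ad_\D^jP=-\dv(T_j\nabla)+V_j$ for $j\geq1$, where $T_j\in S^0$ and $V_j\in S^{-2}$ are supported in $\{r\geq r_0\}$. On this set $r^{-2}\leq C\lambda^2$. So the operators $\lambda^{-2}P_j:\G\to\G^*$ are uniformly bounded. By Taylor's formula, $e^{-s\D}Pe^{s\D}:\G\to\G^*$ is norm smooth in $s$. Differentiating the inverse, we see that $\ad_\D^jB$ is a linear combination of products
\begin{equation}\label{prod}
B(\lambda^{-2}P_{j_1})B\cdots(\lambda^{-2}P_{j_n})B,
\end{equation}
which are uniformly bounded from $\G^*$ to $\G$.

\smallskip
\noindent{\it Item 2.} For $u\in\mathcal C$ we have $(P_1u,u)=2\re(Pu,\D u)$. In this form, (\ref{commest}) extends to ${\rm Dom}(P)$ by density. Let $v=\Pi v$ and $u=Bv$. Then $\E(u)=\lambda^2(Bv,v)\geq\frac14\lambda^2\|v\|^2$ and $(P-\lambda^2)u=\lambda^2(1-2B)v$. Hence
$$-(i[B,A]v,v)=\lambda^{-2}(P_1u,u)\geq\big(\tfrac c2-2Cc_1^2\big)\|v\|^2 ,$$
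which suffices if $c_1$ is small.

\smallskip
\noindent{\it Item 3.} Given $s$, we may replace $w$ by the equivalent weight $K+r/\ell$, with $K$ large. Then $|\nabla\log w|\leq C\lambda/K$. Conjugation by $w^s$, or by its bounded truncations, changes the form $1+\lambda^{-2}P$ on $\G$ by $O(1/K)$. Thus $B$ maps $w^{-s}\G^*$ to $w^{-s}\G$ uniformly, and so do the products (\ref{prod}). It remains to note that $|\delta\D u|\leq Cw(\lambda^{-1}|\nabla u|+|u|)$ pointwise.

\smallskip
Proposition \ref{abs} now gives (\ref{res}), since $(\delta\lambda^2)^{-1}=c_1^{-1}F^N\ell/\lambda$.
\end{proof}

\subsection{Periodic media}\label{subper}

We prove here the resolvent estimate of Theorem \ref{thper}. Let $\lambda\leq1$ and $L=-\dv({\bf a}\nabla)$. After conjugation by $\mu^{1/2}$, we work on $L^2(dx)$ with
$$B=\mu^{1/2}Q\mu^{1/2},\qquad Q=\lambda^2(L+\lambda^2\mu)^{-1}.$$
Let $\G$ be $H^1$ with the norm $\|u\|+\lambda^{-1}\|\nabla u\|$. Then $Q:\G^*\to\G$ is uniformly bounded. With $T_ju=u(\cdot+e_j)$, set
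$$S_j=\tfrac12(T_j-T_j^{-1}),\qquad S_j'=\tfrac12(T_j+T_j^{-1}),\qquad\D=\sum_j\big(x_jS_j+\tfrac12S_j'\big).$$
On the Fourier side, $\D$ generates the action on half densities of the flow of $-\sum_j\sin\xi_j\,\partial_{\xi_j}$. Hence $e^{s\D}=e^{isA}$ is unitary, and it preserves $H^1$ and the polynomially weighted $L^2$ spaces. We apply Proposition \ref{abs} with $w=\scal{\lambda x}$ and $\delta=\frac12$.

\smallskip
\noindent{\it Items 1 and 3.} Let $\mathcal A$ be the algebra of finite sums $\sum_{n\in\Z^d}c_n(x)T^n$ such that $\delta^\alpha c_n=O(\scal x^{-|\alpha|})$ for all $\alpha$. It contains $\mu$, $\mu^{1/2}$ and the entries of ${\bf a}$. The formula
$$[cT^n,x_jT^{n'}]=\big(n_jc+x_j(c-c(\cdot+n'))\big)T^{n+n'}$$
shows that $[\mathcal A,\D]\subset\mathcal A$. We also have
$$[\partial_j,\D]=S_j,\qquad[S_j,\D]=S_j'S_j,\qquad S_j=M_j\partial_j,$$
where $M_j$ is the average over the segment $[-e_j,e_j]$.

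It follows that $\ad_\D^kL=\sum\partial_iK_{ij}\partial_j$, where the $K_{ij}$ are bounded and move supports by a bounded distance. As in the previous subsection, $\ad_\D^kQ$ then maps $w^{-s}\G^*$ to $w^{-s}\G$ uniformly. Now $\ad_\D^kB$ is a sum of terms $K_1(\ad_\D^nQ)K_2$ with $K_1,K_2\in\mathcal A$, which gives item 1. Item 3 follows because $\D K_1=K_1\D-[K_1,\D]$ maps $w^{-s-1}\G$ to $w^{-s}L^2$ uniformly.

\smallskip
\noindent{\it Item 2.} Let $v=\Pi v$ with $\|v\|=1$, and let $u=Q\mu^{1/2}v=\mu^{-1/2}Bv$. Then $u$ lies in the spectral subspace of $P$ for $[\lambda^2/3,3\lambda^2]$, and
$$\|u\|+\lambda^{-1}\|\nabla u\|+\lambda^{-2}\|Lu\|\leq C,\qquad(Lu,u)\geq\lambda^2/48 .$$
With $Su=(S_1u,\dots,S_du)$, we compute
\begin{multline}\label{percomm}
-(i[B,A]v,v)=2\lambda^{-2}\re({\bf a}\nabla u,Su)\\
+\lambda^{-2}([{\bf a},\D]\nabla u,\nabla u)+([\mu,\D]u,u)-2\re([\mu^{1/2},\D]u,v).
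\end{multline}
Below, $o(\cdot)$ refers to $\lambda\to0$ and is uniform in $v$.

Write $u=e^{-P/\lambda^2}u_1$ with $\|u_1\|\leq C$. Nash's size and H\"older estimates for the heat equation (see \cite{SC}) give $\|u\|_\infty\leq C\lambda^{d/2}$. They also show that the oscillation of $u$ on a fixed ball is $O(\lambda^{d/2+\alpha})$, for some $\alpha>0$. By the Caccioppoli inequality and $d\geq2$,
\begin{equation}\label{locsmall}
\|u\|_{L^2(\Omega)}+\lambda^{-1}\|\nabla u\|_{L^2(\Omega)}=o(1)\qquad\text{for each fixed ball }\Omega .
\end{equation}
By (\ref{Hper}), the three commutators in the second line of (\ref{percomm}) have coefficients $O(\epsilon)$ outside a ball. So this line is $O(\epsilon)+o(1)$, where the constant in $O(\epsilon)$ depends only on $d$ and $K_0$.

For the first line we use the equation
$$L\delta_ju=\delta_jLu+\dv\big((\delta_j{\bf a})\nabla T_ju\big).$$
We test it against $\delta_ju$, noting that $\|\delta_j^*\delta_ju\|\leq\|\nabla\delta_ju\|$. With (\ref{locsmall}) this gives
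$$\|\nabla\delta_ju\|\leq C\|Lu\|+C\|\scal x^{-1}\nabla u\|=o(\lambda).$$
Let $\tilde u$ have Fourier transform $\zeta(2|\xi|)\hat u$. We have $\|u-\tilde u\|\leq C\lambda$, and
$$|\sin\xi_j-\xi_j\zeta(2|\xi|)|\leq C|\xi|\sum_k|e^{i\xi_k}-1|,\qquad\xi\in\R^d.$$
Hence $\|Su-\nabla\tilde u\|=o(\lambda)$, and
$$({\bf a}\nabla u,Su)=(Lu,\tilde u)+o(\lambda^2)=(Lu,u)+o(\lambda^2).$$
Altogether, (\ref{percomm}) is at least $\frac1{24}-C\epsilon-o(1)$. This proves item 2 for small $\epsilon$ and $\lambda\leq\lambda_0$, and (\ref{res}) follows.\hfill$\Box$

\section{Local energy decay}

In Subsections \ref{subspec} and \ref{subtime} we use only two facts: the estimate (\ref{res}) on a bounded range $\lambda\leq\lambda_1$, and the finite propagation speed of $\cos(t\sqrt P)$. Both hold in the setting of Theorem \ref{thper} if $\lambda_1<\lambda_0$. In that setting, (\ref{heat}) holds with $\gamma=\scal t^{-d/2}$ by Nash's bound. So these two subsections also complete the proof of Theorem \ref{thper}.

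\subsection{The spectral measure near zero}\label{subspec}

The first lemma is an instance of the finite speed method of \cite{CGT}.

\begin{lemm}\label{fps}
Let $\varphi\in C_0^\infty(0,\infty)$, $0\leq s<\nu$ and $N>s$. For $\lambda\leq\lambda_1$,
$$\big\|\scal{\lambda r}^s\varphi(\sqrt P/\lambda)u\big\|\leq C\big\|\scal{\sqrt P/\lambda}^{-N}u\big\|+C\lambda^\nu\|r^\nu u\| .$$
\end{lemm}

\begin{proof}
On $\{\lambda r\leq1\}$ the Spectral Theorem suffices. Extend $\varphi$ to an even function. For $n\geq0$, define $\varphi_n$ by $\widehat{\varphi_n}(t)=\zeta(K2^{-n}|t|)\widehat\varphi(t)$. Then
$$|\varphi_n|\leq C,\qquad|\varphi-\varphi_n|(x)\leq C2^{-nN}\scal x^{-N}.$$
The function $r$ is Lipschitz. So, if $K$ is large, the values of $\varphi_n(\sqrt P/\lambda)u$ on $\{\lambda r\geq2^n\}$ depend only on those of $u$ on $\{\lambda r\geq2^{n-1}\}$. Therefore
$$\|\varphi(\sqrt P/\lambda)u\|_{L^2(\lambda r\geq2^n)}\leq C2^{-nN}\big\|\scal{\sqrt P/\lambda}^{-N}u\big\|+C2^{-n\nu}\lambda^\nu\|r^\nu u\| .$$
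Multiply by $2^{ns}$ and sum over $n$.
\end{proof}

Let $\gamma,D,\nu,u$ be as in Theorem \ref{thmain}, and let $\sigma_u$ be the spectral measure of $\sqrt P$ associated with $u$. The heat estimate (\ref{heat}) is equivalent to
\begin{equation}\label{mass}
\sigma_u([0,\lambda])\leq C\gamma(\lambda^{-2}),\qquad\lambda>0 .
\end{equation}
In one direction, use ${\bf 1}_{[0,\lambda]}(x)\leq e^{1-x^2/\lambda^2}$. In the other, decompose dyadically and use (\ref{rate}). The next proposition shows that (\ref{mass}) can be differentiated.

\begin{prop}\label{density}
Assume (\ref{mass}) and let $J=[2D]+2$. On $(0,\lambda_1)$ one has $d\sigma_u=\varrho(\lambda)\,d\lambda/\lambda$, with
$$|(\lambda\partial_\lambda)^j\varrho(\lambda)|\leq C\gamma(\lambda^{-2})\quad\text{a.e.},\qquad0\leq j\leq J .$$
\end{prop}

\begin{proof}
Fix $s\in(J+\frac12,\nu)$ and $\varphi\in C_0^\infty(0,\infty)$ equal to $1$ near $1$. Near a given $\lambda$ we have $\sigma_u=\sigma_v$, where $v=\varphi(\sqrt P/\lambda)u$. By Stone's formula, the spectral measure of $P$ for $v$ is the weak limit of $\pi^{-1}\im((P-E-i\epsilon)^{-1}v,v)\,dE$ as $\epsilon\downarrow0$. Its $j$-th derivative in $E$ is thus controlled by (\ref{res}) with $k=j+1$. Near $\lambda$, this gives
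$$|(\lambda\partial_\lambda)^j\varrho|\leq C\|\scal{\lambda r}^sv\|^2,\qquad j\leq J.$$
We apply Lemma \ref{fps} with $N>\max(s,D)$. By (\ref{mass}) and (\ref{rate}),
$$\big\|\scal{\sqrt P/\lambda}^{-N}u\big\|^2\leq C\sum_{n\geq0}4^{-nN}\gamma(4^{-n}\lambda^{-2})\leq C\gamma(\lambda^{-2}).$$
Finally $\lambda^{2\nu}\leq C\gamma(\lambda^{-2})$, again by (\ref{rate}).
\end{proof}

\subsection{Time decay}\label{subtime}

Let $\Phi(\lambda)$ be one of $\lambda^2$, $\sqrt{\lambda^2+m^2}-m$ and $\lambda$, and let $p=2$, $2$ and $1$ respectively. On bounded sets, $\Phi$ and $\lambda\Phi'$ are comparable to $\lambda^p$, and $(\lambda\partial_\lambda)^j\Phi=O(\lambda^p)$ for all $j$. We put $\lambda_t=t^{-1/p}$ and
$$W(z)=\int e^{-z\Phi(\lambda)}\psi(\lambda^2)\,d\sigma_u(\lambda),\qquad\re z\geq0 .$$
Each of (\ref{schr}), (\ref{kg}) and (\ref{wave}) then reads $|W(it)|\leq C\gamma(\lambda_t^{-2})$.

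\begin{proof}[Proof of Theorem \ref{thmain}]
Assume (\ref{mass}), and let $t\geq1$. We insert in $W(it)$ the partition of unity
$$1=\zeta(\lambda/\lambda_t)+\sum_{n\geq1}\varphi\big(2^{-n}\lambda/\lambda_t\big),\qquad\varphi(x)=\zeta(x)-\zeta(2x).$$
The first piece is $O(\gamma(\lambda_t^{-2}))$ by (\ref{mass}). In the $n$-th piece, $t\lambda\Phi'$ is comparable to $2^{np}$, and we integrate by parts $J$ times. By Proposition \ref{density} and (\ref{rate}), this piece is at most
\begin{equation}\label{piece}
C2^{-npJ}\gamma(4^{-n}\lambda_t^{-2})\leq C2^{n(2D-pJ)}\gamma(\lambda_t^{-2})\leq C2^{-n}\gamma(\lambda_t^{-2}).
\end{equation}
Summing over $n$ proves (\ref{schr})--(\ref{wave}), in fact for every $\psi\in C_0^\infty(\R)$. For $\lambda^{-1}\sin(t\lambda)$, each piece acquires an extra factor of at most $Ct$.

Conversely, assume that $|W(it)|\leq C\gamma(t^{2/p})$ for $t\geq0$. Since $W(-it)=\overline{W(it)}$, (\ref{rate}) gives
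$$|W(is)|\leq C\max(1,t/|s|)^{2D/p}\,\gamma(t^{2/p}),\qquad s\neq0,\ t>0 .$$
The function $W$ is bounded and continuous on the closed half plane, and holomorphic inside. Therefore
$$\log|W(t)|\leq\frac1\pi\int_\R\log|W(is)|\,\frac{t\,ds}{t^2+s^2}\leq\log\gamma(t^{2/p})+C .$$
For large $t$ we have $W(t)\geq c\,\sigma_u([0,\lambda_t])$, because $\psi\geq0$ and $\psi=1$ near $0$. This proves (\ref{mass}) for small $\lambda$. For the other values of $\lambda$ it follows from $\|u\|\leq1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thasym}]
The function $H/H(0)$ is nonincreasing and regularly varying, so it is a rate of order $D+1$. As $u$ has compact support, (\ref{piece}) applies with this rate. By Karamata's Tauberian theorem \cite{BGT},
$$\sigma_u([0,\lambda])\sim H(\lambda^{-2})/\Gamma(D+1),\qquad\lambda\to0.$$
Hence the image of $\sigma_u/H(\lambda_t^{-2})$ under $\lambda\mapsto x=\lambda/\lambda_t$ converges vaguely on $[0,\infty)$ to $2\Gamma(D)^{-1}x^{2D-1}dx$. Take $\Phi(\lambda)=\lambda^p$. By (\ref{piece}), for every $n$,
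$$\limsup_{t\to\infty}\Big|\frac{W(it)}{H(\lambda_t^{-2})}-\frac2{\Gamma(D)}\int_0^\infty e^{-ix^p}\zeta(2^{-n}x)\,x^{2D-1}dx\Big|\leq C2^{-n}.$$
As $n\to\infty$, the integral tends to $p^{-1}\Gamma(2D/p)e^{-i\pi D/p}$.
\end{proof}

\subsection{High frequencies}

\begin{proof}[Proof of Theorem \ref{thall}]
Let $\varphi$ range over a bounded subset of $C_0^\infty(0,\infty)$. Let $\lambda\geq1$, $t\geq1$, $j\geq1$ and $\nu>j+\frac12$. If $\|r^\nu u\|\leq1$, then (\ref{res}) and Stone's formula show that the density of $\sigma_u$ and its first $j$ derivatives are $O(e^{CC_0\lambda})$ on the support of $\varphi(\cdot/\lambda)$. Integration by parts gives
\begin{equation}\label{high}
\big\|r^{-\nu}U(t)\varphi(\sqrt P/\lambda)r^{-\nu}\big\|\leq C\lambda e^{CC_0\lambda}\big(t\Phi'(\lambda)\big)^{-j}.
\end{equation}

\noindent{\it Item 1.} Apply Lemma \ref{hardy} to $\zeta(\lambda r)u$, and use $r^{-1}\leq\lambda$ where $\lambda r\geq1$. This yields $\|r^{-1/2}u\|^2\leq C\lambda^{-1}\E(u)$ for all $\lambda>0$. Taking $\lambda=t^{-1/2}$, we obtain
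$$\|r^{-1/2}e^{-tP}r^{-1/2}\|\leq C\scal t^{-1/2}.$$
So (\ref{heat}) always holds with $\gamma=\scal t^{-1/2}$. We treat bounded frequencies by the proof of Theorem \ref{thmain}, and the others by (\ref{high}) with $j=1$. If $\lambda_*=c\log t$ with $c$ small, then for large $t$
$$\big\|r^{-5}U(t)(1+P)^{-s/2}\zeta(\sqrt P/\lambda_*)r^{-5}\big\|\leq Ct^{-1/2}.$$
By interpolation with the unweighted bound, any weight $r^{-\nu}$ with $\nu>0$ still gives a negative power of $t$. The remaining operator $U(t)(1+P)^{-s/2}(1-\zeta)(\sqrt P/\lambda_*)$ has norm at most $\lambda_*^{-s}$.

\smallskip
\noindent{\it Item 2.} Now $C_0=0$. Let $J=[2D]+2$, so that $t^{-J}\leq C\gamma(t^2)\leq C\gamma(t)$. For the Schr\"odinger group, (\ref{high}) with $j=J$ gives $C\lambda^{1-J}t^{-J}$, which is summable over dyadic $\lambda\geq1$.

For the other groups, we interpolate (\ref{high}), taken with a large $j$ and the weight $r^{-j-1}$, against the unweighted bound. This gives $C\lambda^{J/j}t^{-J}$ with the weight $r^{-J-J/j}$. We choose $j$ such that $J/j<\min(\epsilon,\frac12)$. The factor $(1+P)^{-\epsilon}$ then makes the dyadic sum converge.
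\end{proof}

\section{An eigenfunction in positive curvature}

We prove Theorem \ref{theig}. The function defining $\Sigma_\epsilon$ has positive definite Hessian, and its $z$-derivative is negative. So $\Sigma_\epsilon$ is a closed convex hypersurface with positive principal curvatures, and it is a graph over an open solid ellipsoid. In particular it is complete, diffeomorphic to $\R^d$ and of positive sectional curvature. The height $z$ is proper and has positive definite Hessian on $\Sigma_\epsilon$.

Let $N_\epsilon=\{|y|^2+\epsilon^{-2}x^2=1\}$. Away from one point, $\Sigma_\epsilon$ is parametrized by
\begin{equation}\label{param}
(y,x)=(1-e^{-t/\epsilon})^{1/2}(y',x'),\qquad z=t+y_1,\qquad(y',x')\in N_\epsilon,\ t>0 .
\end{equation}
Thus $\Sigma_\epsilon$ converges to the cylinder $N_\epsilon\times\R$ exponentially fast, with all derivatives. This gives the remaining assertions on $r$.

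We call a function \emph{odd} if it is odd under the isometry $y_2\mapsto-y_2$; this is where we need $d\geq3$. We show that the Laplacian on odd functions has spectrum below its essential spectrum.

Let $\mathbb B$ be the unit ball of $\R^{d-1}$, and let $\Lambda$ be its first nonzero Neumann eigenvalue. It is the minimum of the Rayleigh quotient over odd functions. It is attained at $\varphi(y)=h(|y|)y_2$, where $h$ is not constant. The function $\varphi$ is smooth up to the boundary and even in $y_1$, and $\partial_1\varphi\not\equiv0$.

\begin{lemm}\label{ess}
On odd functions, the essential spectrum of the Laplacian of $\Sigma_\epsilon$ is contained in $[\Lambda-o(1),\infty)$ as $\epsilon\to0$.
\end{lemm}

\begin{proof}
Each half $\{\pm x\geq0\}$ of $N_\epsilon$ has the metric $ds^2+\rho(s)^2g_{\mathbb S^{d-2}}$, with $0\leq s\leq l$ and $1\leq l\leq1+\epsilon$. The function $\rho$ is concave, with $\rho(0)=0$, $\rho(l)=1$ and $\rho'\leq1$. Hence $s/l\leq\rho(s)\leq s$. So each half is $(1+\epsilon)$-bi-Lipschitz to $\mathbb B$, by a map that commutes with the reflection.

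It follows that odd functions on $N_\epsilon$, and then on $N_\epsilon\times\R$, have Rayleigh quotient at least $\Lambda-o(1)$. By (\ref{param}), the same is true of odd functions on $\Sigma_\epsilon$ supported outside a large compact set. The decomposition principle for the essential spectrum gives the lemma.
\end{proof}

As $\epsilon\to0$, the hypersurface $\Sigma_\epsilon$ flattens onto two copies of the obliquely truncated cylinder
$$\Omega=\{(y,z):y\in\mathbb B,\ z>y_1\}.$$

\begin{lemm}\label{test}
There is a real odd function $U\in C^\infty(\overline\Omega)$, vanishing for large $z$, such that
$$q(U):=\int_\Omega|\nabla U|^2-\Lambda U^2<0 .$$
\end{lemm}

\begin{proof}
For $R\geq2$, let $U_R=\varphi(y)\zeta(z/R)$ and $c_R=\int_0^\infty\zeta(z/R)^2dz$. Then
$$q(U_R)=\int_{\mathbb B}\big(|\nabla\varphi|^2-\Lambda\varphi^2\big)(c_R-y_1)\,dy+O(R^{-1}).$$
The integral vanishes, since $|\nabla\varphi|^2-\Lambda\varphi^2$ has mean zero and is even in $y_1$.

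Let $V=\partial_1\varphi(y)\zeta(z)$, which is odd. On its support $U_R=\varphi$, and $\varphi$ satisfies the eigenvalue equation and the Neumann condition on the lateral boundary of $\Omega$. Green's formula thus leaves only the oblique face, and the bilinear form associated with $q$ satisfies
$$q(U_R,V)=\int_{\mathbb B}(\partial_1\varphi)^2dy=:c_0>0 .$$
Hence $q(U_R-\sigma V)=O(R^{-1})-2\sigma c_0+\sigma^2q(V)$. Choose $\sigma>0$ small, and then $R$ large.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{theig}]
The hypersurface $\Sigma_\epsilon$ is the union of the graphs $x=\pm f_\epsilon(y,z)$, where
$$f_\epsilon=\epsilon\big(1-|y|^2-e^{(y_1-z)/\epsilon}\big)^{1/2}.$$
This function is defined on a convex set $\Omega_\epsilon$, which increases to $\Omega$ as $\epsilon\downarrow0$. It is concave and takes values in $[0,\epsilon]$, so its variation along any line is at most $2\epsilon$. Therefore $\int_{\Omega_\epsilon\cap\{z\leq Z\}}|\nabla f_\epsilon|=O(\epsilon)$ for each fixed $Z$. The volume density $(1+|\nabla f_\epsilon|^2)^{1/2}{\bf 1}_{\Omega_\epsilon}$ thus tends to ${\bf 1}_\Omega$ in $L^1(\{z\leq Z\})$.

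We view the function $U$ of Lemma \ref{test} as an odd function on $\Sigma_\epsilon$, independent of $x$. Its tangential gradient is at most $|\nabla U|$. So the upper limit of its Rayleigh quotient on $\Sigma_\epsilon$, as $\epsilon\to0$, is at most
$$\int_\Omega|\nabla U|^2\Big/\int_\Omega U^2\ <\ \Lambda .$$
By Lemma \ref{ess} and the min-max principle, the Laplacian on odd functions has an eigenvalue when $\epsilon$ is small.
\end{proof}

\end{document}
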